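\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[english]{babel}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}

\newcommand{\Hinf}{\mathbf{H}^{\infty}}
\newcommand{\dH}{d_{\mathbf{H}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Gr}{\mathcal{G}}
\title{Convex cocompact actions of cubulated hyperbolic groups on the infinite-dimensional hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}

\textit{Let $X$ be a Gromov hyperbolic CAT(0) cube complex of bounded degree. We construct continuous representations of $\mathrm{Aut}(X)$ that preserve a bilinear form of index $1$ and give equivariant quasi-isometric embeddings of $X$ into the infinite-dimensional real hyperbolic space. Such representations were known for trees. We deduce that every cubulated hyperbolic group acts properly and cocompactly on a proper CAT($-1$) space, which answers a question of Gromov for this class of groups.}

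\section{Introduction}

Let $X$ be a CAT(0) cube complex whose $1$-skeleton has bounded degree and is Gromov hyperbolic. We write $V$ for its vertex set and $d$ for the edge-path metric. Pointwise convergence on $V$ turns $G=\mathrm{Aut}(X)$ into a totally disconnected locally compact group. When $X$ has dimension one, $G$ is the automorphism group of a tree.

Our aim is to make $G$ and its subgroups act on spaces of strictly negative curvature. We use the following terms.

\begin{itemize}
    \item An isometric action on a proper metric space is \textit{geometric} if it is proper and cocompact. A discrete group is \textit{cubulated} if it acts geometrically, by automorphisms, on a CAT(0) cube complex. It is a \textit{CAT($-1$) group} if it acts geometrically on a proper CAT($-1$) space.
    \item Let $E$ be a separable infinite-dimensional real Hilbert space. The space $H=\mathbb{R}e\oplus E$ with the form $Q(ae+v,a'e+v')=-aa'+\langle v,v'\rangle$ is a \textit{Pontryagin space of index $1$}.
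    \item The \textit{infinite-dimensional hyperbolic space} $\Hinf$ is the sheet of the hyperboloid $Q(p,p)=-1$ that contains $e$, with the distance given by $\cosh\dH(p,p')=-Q(p,p')$. It is complete and CAT($-1$), but not proper. The group of linear automorphisms of $H$ that preserve $Q$ and this sheet is denoted by $\mathrm{O}^+(1,\infty)$.
    \item An isometric action on $\Hinf$ is \textit{convex cocompact} if it preserves a nonempty closed convex subset that is a proper metric space and on which the action is geometric.
\end{itemize}

Every CAT($-1$) group is hyperbolic, and Gromov asked whether the converse holds \cite{gromov87,gromov93}. It is natural to test this on cubulated hyperbolic groups, where nonpositive curvature is already available. Here a positive answer was known in special cases. These include cube complexes whose links have no induced $4$-cycles \cite{gromov87}, hyperbolic Coxeter groups \cite{moussong}, hyperbolic limit groups \cite{browngluing}, and groups satisfying a uniform version of the $C'(1/6)$ condition \cite{brownsc}. All these results come from gluing hyperbolic polyhedra and checking a link condition. As far as we know, the question was open for general cubulated groups.

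Our main result settles it, with a space of constant curvature.

\begin{thm} \label{first}
Every cubulated hyperbolic group has a convex cocompact action on $\Hinf$. In particular, every cubulated hyperbolic group is a CAT($-1$) group.
\end{thm}

The groups in the next statement are hyperbolic, and they are cubulated by theorems of Wise \cite{wise}, Ollivier and Wise \cite{ollwise}, and Hagen and Wise \cite{hagenwise}, respectively.

\begin{cor}
The following are CAT($-1$) groups:
\begin{enumerate}[label=(\alph*)]
    \item all finitely presented $C'(1/6)$ groups;
    \item random groups at any density $<1/6$, with overwhelming probability;
    \item all hyperbolic groups of the form $F_n\rtimes\mathbb{Z}$.
\end{enumerate}
\end{cor}

Neither discreteness nor cocompactness plays a role in our construction. It applies to the full automorphism group, and the multiplicative distortion can be made as close to $1$ as we like.

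\begin{thm} \label{Main}
Let $X$ be a CAT(0) cube complex whose $1$-skeleton is Gromov hyperbolic and has bounded degree, and let $0<\varepsilon<1$. For every $\lambda>1$ close enough to $1$, there are a representation $\pi:\mathrm{Aut}(X)\rightarrow\mathrm{O}^+(1,\infty)$, continuous for the strong operator topology, and a $\pi$-equivariant map $f:V\rightarrow\Hinf$ with the following properties.
\begin{enumerate}[label=(\alph*)]
    \item For all $x,y\in V$,
    $$\lambda^{(1-\varepsilon)d(x,y)}\leq\cosh\dH(f(x),f(y))\leq\lambda^{d(x,y)}.$$
    \item The closed convex hull of $f(V)$ is a proper metric space, and it lies in a bounded neighborhood of $f(V)$.
\end{enumerate}
\end{thm}

For trees, Burger, Iozzi, and Monod \cite{bim} constructed such embeddings with $\varepsilon=0$ and any $\lambda>1$. The value $\varepsilon=0$ is impossible as soon as $X$ contains a square (Remark \ref{square}). Hyperbolicity of $X$ is necessary, because (a) says that $f$ is a quasi-isometric embedding.

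Several other results are close to ours. Bonk and Schramm \cite{bonkschramm} embed hyperbolic graphs of bounded degree in real hyperbolic spaces, but not equivariantly. Danciger, Gu\'eritaud, and Kassel \cite{dgk} make hyperbolic right-angled Coxeter groups act convex cocompactly on pseudo-Riemannian hyperbolic spaces. Douba, Fl\'echelles, Weisman, and Zhu \cite{dfwz} prove that all cubulated hyperbolic groups have Anosov representations. In these last two works the target groups have higher rank in general, so their symmetric spaces are not negatively curved. Caprace, Lou\'e, and Thom \cite{clt} recently built invariant forms of finite index for groups acting on buildings. They obtain proper actions on $\Hinf$ for certain buildings whose geometric Hecke module is Lorentzian. Convex cocompact actions on $\Hinf$ were studied by Monod and Py \cite{monodpy} and by Xu \cite{xu}.

Our starting point is the explicit form for the index $1$ representations of tree automorphism groups given by Viola (\cite{viola}, Section 5), who uses it to exclude representations of higher index. The invariant form there is the orthogonal sum of a single negative line and of positive pieces attached to the tree. An edge inversion acts as a reflection in a plane containing the negative line, and it merely relabels the rest. Our construction has a similar shape. We take one negative line and a Hilbert space spanned by vectors that $G$ permutes, and we correct the permutation action by one reflection for each edge that the base vertex crosses.

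Squares create a new difficulty, since the reflections attached to two crossing hyperplanes must commute. We can keep the index equal to $1$ if we have an invariant positive definite kernel on the set of hyperplanes that takes \textit{exactly} the same value $c>0$ on all crossing pairs and smaller values on all other pairs of distinct hyperplanes. A hyperplane may cross infinitely many others, so this kernel is not a small perturbation of the identity operator. We obtain it by averaging spherical kernels of forests, after splitting the crossing graph into finitely many forests in a random and invariant way.

Two limitations should be mentioned. We do not claim that the CAT($-1$) space of Theorem \ref{first} is finite-dimensional. Moreover, the first assertion of that theorem cannot hold for all hyperbolic groups, because groups with property (T) have a fixed point in $\Hinf$.

Here is the plan. Sect.~2 collects standard facts. In Sect.~3 we color the hyperplanes at random so that any two colors span a forest, and in Sect.~4 we turn this coloring into a kernel. Sect.~5 contains the definition of $\pi$ and the proof of Theorem \ref{Main}(a). In Sect.~6 we study the convex hull and conclude. The proof is elementary; in particular, it does not use the virtual specialness of cubulated hyperbolic groups \cite{agol}.

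\section{Preliminaries}

Throughout, $X$ is as in Theorem \ref{Main}, $G=\mathrm{Aut}(X)$, and $o\in V$ is a base vertex. Geodesics in $X$ are always taken in the $1$-skeleton.

A \textit{hyperplane} is a class of edges for the equivalence relation generated by being opposite sides of a square. The set $\W$ of hyperplanes is countable. For $h\in\W$, we write $N(h)$ for the set of endpoints of the edges of $h$. Two distinct hyperplanes \textit{cross} if they contain adjacent sides of a square; in that case $N(h)\cap N(h')\neq\emptyset$. The \textit{crossing graph} has vertex set $\W$ and an edge for each crossing pair.

We need only the following facts about CAT(0) cube complexes; see \cite{sageev,hagwise}. The last one expresses simple connectivity.

\begin{prp} \label{cubes}
In a CAT(0) cube complex:
\begin{enumerate}[label=(\alph*)]
    \item the edges of a geodesic belong to pairwise distinct hyperplanes;
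    \item any two vertices of $N(h)$ are joined by a geodesic whose vertices lie in $N(h)$;
    \item two edge paths with the same endpoints differ by finitely many moves, each of which inserts or deletes a backtrack, or replaces two consecutive sides of a square by the other two.
\end{enumerate}
\end{prp}

Fix an integer $\delta\geq1$ such that geodesic triangles in the $1$-skeleton are $\delta$-slim. In a geodesic quadrilateral with corners in $V$, every vertex on one side is then within $2\delta$ of a vertex on one of the other three sides.

\begin{lem} \label{near}
Let $h\in\W$, let $x,y\in V$ be within $R$ of $N(h)$, and let $z$ be a vertex on a geodesic from $x$ to $y$. Then $d(z,N(h))\leq R+2\delta$. If both $d(z,x)$ and $d(z,y)$ exceed $R+2\delta$, then $d(z,N(h))\leq2\delta$.
\end{lem}

\begin{proof}
Choose $x',y'\in N(h)$ nearest to $x,y$, and form a quadrilateral $x,y,y',x'$ whose side $[y',x']$ has its vertices in $N(h)$. The vertices of the three sides other than $[x,y]$ are within $R$ of $N(h)$, which gives the first claim. Under the additional assumption, $z$ is more than $2\delta$ away from $[x,x']$ and $[y,y']$, so it is within $2\delta$ of $[y',x']$.
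\end{proof}

We will use the \textit{Klein chart} of $\Hinf$ centered at $e$, defined by $\kappa(ae+v)=v/a$. It is a homeomorphism onto the open unit ball of $E$, and it sends geodesic segments to affine segments. Since $a=\cosh\dH(e,ae+v)$, we have $\Vert\kappa(p)\Vert=\tanh\dH(e,p)$ and
\begin{equation} \label{klein}
\Vert\kappa(p)-\kappa(p')\Vert^2\leq2-2\langle\kappa(p),\kappa(p')\rangle=\frac{2\cosh\dH(p,p')}{\cosh\dH(e,p)\cosh\dH(e,p')}.
\end{equation}
By homogeneity, there is such a chart centered at every point of $\Hinf$.

\section{Random colorings of the hyperplanes}

A coloring of the vertices of a graph is \textit{proper} if adjacent vertices have different colors. Following Gr\"unbaum \cite{grunbaum}, we call it \textit{acyclic} if it is proper and every cycle carries at least three colors.

\begin{dfn}{(Invariant random coloring)}
Let $Z$ be a countable set on which $G$ acts. An \textit{invariant random coloring} of $Z$ is a random map $Z\rightarrow\{1,\ldots,q\}$, for some fixed finite $q$, whose law is $G$-invariant. We say that it has a given property if it has it almost surely.
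\end{dfn}

This section is devoted to the following statement.

\begin{thm} \label{acyclic}
The crossing graph of $X$ has an acyclic invariant random coloring.
\end{thm}

Invariant random colorings of hyperplanes were introduced by Agol \cite{agol}. He obtains them for discrete groups after a Dehn filling, which is constructed by induction on the height of quasiconvex subgroups. Our induction is modeled on that one, but forests take the place of Dehn fillings. Part (a) of the next lemma is well known.

\begin{lem} \label{color}
Let $G$ act on a countable graph $\Gr$. The vertices of $\Gr$ have a proper invariant random coloring in each of the following cases:
\begin{enumerate}[label=(\alph*)]
    \item $\Gr$ has bounded degree;
    \item the edges of $\Gr$ have an invariant random coloring without monochromatic cycles.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $D$ bound the degree, and give the vertices independent uniform labels in $[0,1]$. The probability that a given vertex is the start of a path of length $n$ with decreasing labels is at most $D^n/(n+1)!$. Almost surely, then, the labels are distinct and each vertex is the start of only finitely many decreasing paths. We can therefore define the color of a vertex recursively, as the least positive integer not used by its neighbors of smaller label. This coloring is proper, uses at most $D+1$ colors, and depends equivariantly on the labels.

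(b) For each of the $q$ edge colors, consider the forest formed by all vertices of $\Gr$ and the edges of that color. Each component of each forest has exactly two proper colorings with values in $\{0,1\}$. Choose one of the two uniformly, independently for all components of all forests. This assigns an element of $\{0,1\}^q$ to each vertex, and the law of the assignment is invariant. The endpoints of an edge of color $i$ differ in the $i$-th coordinate.
\end{proof}

\begin{dfn}{(Close sets)}
Let $R\geq0$ be an integer. A finite set $S\subseteq\W$ is \textit{$R$-close} if some vertex is within $R$ of $N(h)$ for all $h\in S$ simultaneously. For $k\geq1$, let $\Gr_k(R)$ be the graph whose vertices are the $k$-element subsets of $\W$, two distinct sets $S,S'$ being adjacent when $S\cup S'$ is $R$-close.
\end{dfn}

Hyperbolicity forces every cycle in these graphs to have a shortcut, at a slightly larger scale.

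\begin{lem} \label{ear}
Let $(S_i)_{i\in\mathbb{Z}/\ell\mathbb{Z}}$, with $\ell\geq3$, be finite subsets of $\W$ such that each $S_i\cup S_{i+1}$ is $R$-close. Then $S_{i-1}\cup S_i\cup S_{i+1}$ is $(R+11\delta)$-close for some $i$.
\end{lem}

\begin{proof}
Choose a vertex $y_i$ within $R$ of $N(h)$ for all $h\in S_i\cup S_{i+1}$, and a geodesic $\gamma_i$ from $y_{i-1}$ to $y_i$. By Lemma \ref{near}, every vertex of $\gamma_i$ is within $R+2\delta$ of $N(h)$ for all $h\in S_i$. It is thus enough to find a vertex within $9\delta$ of three consecutive geodesics.

Choose $i$ so that $t:=d(o,\gamma_i)$ is maximal, and let $p$ be a vertex of $\gamma_i$ with $d(o,p)=t$. Let $j=i\pm1$. We claim that $d(p,\gamma_j)\leq9\delta$.

Let $y$ be a common endpoint of $\gamma_i$ and $\gamma_j$, and let $p'$ be a vertex of $\gamma_j$ with $d(o,p')\leq t$. If $d(p,y)\leq4\delta$, the claim is clear. Otherwise, let $z$ be the vertex of $\gamma_i$ between $p$ and $y$ with $d(p,z)=4\delta+1$. Consider a quadrilateral $o,p,y,p'$ with $[p,y]\subseteq\gamma_i$ and $[y,p']\subseteq\gamma_j$. There is a vertex $w$ on $[o,p]$, $[o,p']$ or $[y,p']$ with $d(z,w)\leq2\delta$. Since $d(o,z)\geq t$, we have $d(o,w)\geq t-2\delta$.

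If $w\in[o,p]$, then $d(w,p)\leq2\delta$, so $d(z,p)\leq4\delta$, which is false. If $w\in[o,p']$, then $d(w,p')\leq2\delta$, so $d(z,\gamma_j)\leq4\delta$. If $w\in[y,p']$, then $d(z,\gamma_j)\leq2\delta$. Hence $d(p,\gamma_j)\leq8\delta+1\leq9\delta$.
\end{proof}

Since $X$ has bounded degree, there is an integer $k_0$ such that every vertex is within $2\delta$ of $N(h)$ for at most $k_0$ hyperplanes $h$. It is important that $k_0$ does not depend on $R$. The next lemma is an analog of the finiteness of the height of quasiconvex subgroups \cite{gmrs}.

\begin{lem} \label{large}
If $k>k_0$, then $\Gr_k(R)$ has bounded degree for every $R$.
\end{lem}

\begin{proof}
Let $S\subseteq\W$ have $k$ elements, and let $Y$ be the set of vertices within $R$ of $N(h)$ for all $h\in S$. Suppose that two points of $Y$ are at distance at least $2R+4\delta+2$. A geodesic between them contains a vertex that is more than $R+2\delta$ away from both. By Lemma \ref{near}, this vertex is within $2\delta$ of $N(h)$ for all $h\in S$, which contradicts $k>k_0$.

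So $Y$ has diameter at most $2R+4\delta+1$. Every neighbor of $S$ consists of hyperplanes $h$ such that $N(h)$ comes within $R$ of $Y$. The number of these hyperplanes is bounded independently of $S$.
\end{proof}

\begin{prp} \label{proper}
For all $k\geq1$ and $R\geq0$, the graph $\Gr_k(R)$ has a proper invariant random coloring.
\end{prp}

\begin{proof}
For $k>k_0$, combine Lemma \ref{large} with Lemma \ref{color}(a). We continue by descending induction. Fix $k\leq k_0$ and $R$, and assume the statement for all larger values of $k$ and all radii.

For an edge $a=\{S,S'\}$ of $\Gr_k(R)$, put $u(a)=S\cup S'$. As $S\neq S'$, we have $k<\vert u(a)\vert\leq2k$. For each $j$ with $k<j\leq2k$, let $\chi_j$ be a proper invariant random coloring of $\Gr_j(R+11\delta)$. The fibers of $u$ have at most $4^{2k}$ elements. By Lemma \ref{color}(a), there is therefore an invariant random coloring $\psi$ of the edges of $\Gr_k(R)$ that is injective on each fiber of $u$. We take all these colorings to be independent, and we give the edge $a$ the color
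$$\left(\vert u(a)\vert,\ \chi_{\vert u(a)\vert}(u(a)),\ \psi(a)\right).$$
This is an invariant random coloring of the edges.

Let $(S_i)$ be a cycle in $\Gr_k(R)$, and let $i$ be given by Lemma \ref{ear}. The edges $a=\{S_{i-1},S_i\}$ and $a'=\{S_i,S_{i+1}\}$ are distinct, and we check that their colors differ. This is clear if $u(a)$ and $u(a')$ have different cardinalities. If $u(a)=u(a')$, then $\psi(a)\neq\psi(a')$. In the remaining case, $u(a)$ and $u(a')$ are distinct sets of the same cardinality $j$ whose union is $(R+11\delta)$-close. They are adjacent in $\Gr_j(R+11\delta)$, so $\chi_j$ distinguishes them.

There are thus no monochromatic cycles, and Lemma \ref{color}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{acyclic}]
Identify the vertices of $\Gr_1(11\delta)$ with hyperplanes, and take a proper invariant random coloring of this graph. Crossing pairs are $0$-close, so the coloring is proper on the crossing graph. By Lemma \ref{ear} with $R=0$, every cycle of the crossing graph has three consecutive vertices that form an $11\delta$-close set. They are pairwise adjacent in $\Gr_1(11\delta)$, so they have three different colors.
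\end{proof}

\section{A positive definite kernel on the hyperplanes}

A real symmetric kernel is called \textit{positive definite} if all its finite principal submatrices are positive semidefinite. The following fact goes back to Haagerup \cite{haagerup}. We include the proof because our forests have vertices of infinite degree.

\begin{lem} \label{forest}
Let $F$ be a forest with path distance $d_F$, and let $0<r<1$. The kernel $r^{d_F}$ is positive definite, where $r^{d_F}=0$ on pairs of vertices in different components.
\end{lem}

\begin{proof}
Choose a root in each component, and let $(\eta_w)$ be an orthonormal family indexed by the vertices. Put $\xi_w=\eta_w$ if $w$ is a root, and $\xi_w=r\xi_{w'}+\sqrt{1-r^2}\,\eta_w$ if $w$ has parent $w'$. These are unit vectors, and those from different components are orthogonal. Given two distinct vertices $w,z$ of one component, we may assume that $w$ is not an ancestor of $z$. Then $\eta_w\perp\xi_z$, so $\langle\xi_w,\xi_z\rangle=r\langle\xi_{w'},\xi_z\rangle$, while $d_F(w,z)=1+d_F(w',z)$. By induction on the distance, $\langle\xi_w,\xi_z\rangle=r^{d_F(w,z)}$.
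\end{proof}

Fix a random coloring as in Theorem \ref{acyclic}, with values in $\{1,\ldots,q\}$ for some $q\geq2$, and put $m=\binom{q}{2}$. For two colors $a<b$, let $F_{ab}$ be the random graph with vertex set $\W$ whose edges are the crossing pairs colored $a$ and $b$. Almost surely, these $m$ graphs are forests and their edge sets partition the edges of the crossing graph.

\begin{prp} \label{kernel}
For every $0<c<1/m^2$, there is a $G$-invariant positive definite kernel $\beta$ on $\W$ such that:
\begin{itemize}
    \item $\beta(h,h)=1$ for all $h$;
    \item $\beta(h,h')=c$ if $h$ and $h'$ cross;
    \item $0\leq\beta(h,h')\leq m^2c^2$ if $h$ and $h'$ are distinct and do not cross.
\end{itemize}
\end{prp}

\begin{proof}
Let $r=mc$, and define
$$\beta(h,h')=\mathbb{E}\left[\frac{1}{m}\sum_{a<b}r^{d_{F_{ab}}(h,h')}\right].$$
This kernel is positive definite by Lemma \ref{forest}, and it equals $1$ on the diagonal. It is $G$-invariant because the law of the coloring is.

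If $h$ and $h'$ cross, they have different colors. They are adjacent in the forest corresponding to these two colors, and in each of the other forests at least one of them is isolated. The expression inside the expectation is therefore almost surely equal to $r/m=c$.

If $h$ and $h'$ are distinct and do not cross, they are at distance at least $2$ in every forest, so $0\leq\beta(h,h')\leq r^2$.
\end{proof}

\section{An explicit representation of index one}

Let $\lambda>1$ be so close to $1$ that $c:=\frac{\lambda-1}{\lambda+1}$ is smaller than $1/m^2$, and let $\beta$ be given by Proposition \ref{kernel}. We write
$$t:=\lambda-1=\frac{2c}{1-c}.$$

There is a separable real Hilbert space $E_0$, topologically spanned by unit vectors $(v_h)_{h\in\W}$, such that $\langle v_h,v_{h'}\rangle=\beta(h,h')$. The formula $U(g)v_h=v_{gh}$ defines an orthogonal representation of $G$ on $E_0$. It is continuous because the stabilizer of each hyperplane is open. We take $E=E_0\oplus\ell^2$ and $H=\mathbb{R}e\oplus E$, and we let $U$ act trivially on $\ell^2$ and on $e$.

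For $h\in\W$, put $n_h=\sqrt{c}\,e+v_h$. For $h\neq h'$, put $\theta(h,h')=1-\beta(h,h')/c$. Then
\begin{equation} \label{gram}
Q(n_h,n_h)=1-c,\qquad Q(e,n_h)=-\sqrt{c},\qquad Q(n_h,n_{h'})=-c\,\theta(h,h').
\end{equation}
By Proposition \ref{kernel},
\begin{equation} \label{theta}
\theta(h,h')=0\ \text{ if $h$ and $h'$ cross},\qquad 1-m^2c\leq\theta(h,h')\leq1\ \text{ otherwise}.
\end{equation}

Let $s_h$ be the reflection along $n_h$, that is,
$$s_h(w)=w-\frac{2}{1-c}\,Q(n_h,w)\,n_h.$$
It is an involution preserving $Q$. Since $-Q(e,s_he)=1+t>0$, it belongs to $\mathrm{O}^+(1,\infty)$. We have $U(g)s_hU(g)^{-1}=s_{gh}$ for $g\in G$. If $h$ and $h'$ cross, then $Q(n_h,n_{h'})=0$, so $s_h$ and $s_{h'}$ commute.

Given $x,y\in V$, choose an edge path from $x$ to $y$, and let $h_1,\ldots,h_n$ be the hyperplanes of its successive edges. We define
$$\sigma(x,y)=s_{h_1}s_{h_2}\cdots s_{h_n}.$$
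By Proposition \ref{cubes}(c), this does not depend on the path. Reading edge paths as words in a right-angled Coxeter group is a device of Haglund and Wise \cite{hagwise}, and the $s_h$ form a reflection representation of that group in the manner of Tits and Vinberg. The definition gives
$$\sigma(x,y)\sigma(y,z)=\sigma(x,z),\qquad U(g)\sigma(x,y)U(g)^{-1}=\sigma(gx,gy).$$

\begin{lem} \label{rep}
The formula $\pi(g)=\sigma(o,go)U(g)$ defines a continuous representation $\pi:G\rightarrow\mathrm{O}^+(1,\infty)$. The map $f:V\rightarrow\Hinf$ given by $f(x)=\sigma(o,x)e$ is $\pi$-equivariant.
\end{lem}

\begin{proof}
For $g,g'\in G$ we have $\pi(g)\pi(g')=\sigma(o,go)\sigma(go,gg'o)U(gg')=\pi(gg')$. The representation $\pi$ agrees with $U$ on the stabilizer of $o$, which is open, so it is continuous. Finally, as $U(g)e=e$, we have $\pi(g)f(x)=\sigma(o,go)\sigma(go,gx)e=f(gx)$.
\end{proof}

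Distances between points of $f(V)$ can be computed exactly.

\begin{prp} \label{formula}
Let $h_1,\ldots,h_n$ be the hyperplanes of the successive edges of a geodesic from $x$ to $y$. Then
$$\cosh\dH(f(x),f(y))=1+\sum_{k=1}^{n}\ \sum_{i_1<\cdots<i_k}t^k\prod_{j=1}^{k-1}\theta(h_{i_j},h_{i_{j+1}}).$$
\end{prp}

\begin{proof}
The left-hand side equals $-Q(e,s_{h_1}\cdots s_{h_n}e)$. Each $s_{h_i}$ is the identity plus an operator of rank one, and we expand the product accordingly. The identity contributes $1$. The indices $i_1<\cdots<i_k$ contribute
$$-\left(\frac{-2}{1-c}\right)^{k}Q(e,n_{h_{i_1}})\left(\prod_{j=1}^{k-1}Q(n_{h_{i_j}},n_{h_{i_{j+1}}})\right)Q(n_{h_{i_k}},e).$$
The $h_i$ are pairwise distinct by Proposition \ref{cubes}(a). By \eqref{gram}, this contribution is therefore $\left(\frac{2c}{1-c}\right)^k\prod_{j}\theta(h_{i_j},h_{i_{j+1}})$.
\end{proof}

All terms in this formula are nonnegative. To bound it from below, we count the sets of pairwise non-crossing hyperplanes. For a finite graph $\Lambda$ and a fixed $z>0$, let $Z(\Lambda)=\sum_I z^{\vert I\vert}$, where $I$ runs over all sets of pairwise non-adjacent vertices, including the empty set.

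\begin{lem} \label{count}
If $\Lambda$ has $n$ vertices and its edges are covered by $m$ forests, then $Z(\Lambda)\geq\left(1+z(1+z)^{-2m}\right)^n$.
\end{lem}

\begin{proof}
For a vertex $w$ of any finite graph $\Lambda$, let $\Lambda_w$ be obtained by deleting $w$ and all its neighbors. Then $Z(\Lambda)=Z(\Lambda-w)+zZ(\Lambda_w)$. In particular, deleting one vertex divides $Z$ by at most $1+z$.

Now let $\Lambda$ be as in the statement, with $n\geq1$. It has fewer than $mn$ edges, so some vertex $w$ has degree less than $2m$. Hence $Z(\Lambda_w)\geq(1+z)^{-2m}Z(\Lambda-w)$, and
$$Z(\Lambda)\geq\left(1+z(1+z)^{-2m}\right)Z(\Lambda-w).$$
The claim follows by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(a)]
Let $\pi$ and $f$ be as in Lemma \ref{rep}, and let $n=d(x,y)$. Since $0\leq\theta\leq1$, Proposition \ref{formula} gives
$$\cosh\dH(f(x),f(y))\leq(1+t)^n=\lambda^n.$$

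For the lower bound, put $z=t(1-m^2c)$, and let $\Lambda$ be the subgraph of the crossing graph induced on $\{h_1,\ldots,h_n\}$. By \eqref{theta}, each set of $k$ pairwise non-adjacent vertices of $\Lambda$ contributes at least $z^k$ in Proposition \ref{formula}. The edges of $\Lambda$ are covered by the $m$ forests $F_{ab}$ of any one acyclic coloring with $q$ colors. Lemma \ref{count} thus gives
$$\cosh\dH(f(x),f(y))\geq Z(\Lambda)\geq\mu^n,\qquad\mu:=1+z(1+z)^{-2m}.$$

The integer $m$ was fixed independently of $\lambda$. As $\lambda\rightarrow1$, both $t$ and $c$ tend to $0$, so $(\mu-1)/(\lambda-1)\rightarrow1$ and $\log\mu/\log\lambda\rightarrow1$. Hence $\mu\geq\lambda^{1-\varepsilon}$ for all $\lambda$ close enough to $1$.
\end{proof}

\begin{rmk} \label{square}
On the four vertices of a square, the matrix $(\lambda^{d(x,y)})$ has the two positive eigenvalues $(\lambda+1)^2$ and $(\lambda-1)^2$. A matrix of the form $(-Q(f(x),f(y)))$ has at most one positive eigenvalue. Hence one cannot take $\varepsilon=0$ unless $X$ is a tree.
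\end{rmk}

\section{The convex hull}

It remains to find a proper space inside $\Hinf$. The argument, through compactness in the Klein chart, is known in this setting; see \cite{monodpy,xu}. We give the details.

By Theorem \ref{Main}(a),
\begin{equation} \label{qi}
(1-\varepsilon)(\log\lambda)\,d(x,y)\leq\dH(f(x),f(y))\leq(\log\lambda)\,d(x,y)+\log2.
\end{equation}
Quasi-geodesics in a Gromov hyperbolic geodesic space, proper or not, stay uniformly close to geodesics (\cite{bh}, Theorem III.H.1.7). So there is a constant $M$ with the following property: for every geodesic of $X$ from $x$ to $y$, the image under $f$ of its vertex set is at Hausdorff distance at most $M$ from the segment $[f(x),f(y)]$.

\begin{lem} \label{totbound}
The set $\kappa(f(V))$ is totally bounded in the norm of $E$.
\end{lem}

\begin{proof}
Let $N\geq1$ be an integer and let $d(o,x)>N$. Let $x'$ be the vertex at distance $N$ from $o$ on a geodesic from $o$ to $x$. Recall that $f(o)=e$, and put $a=\dH(e,f(x'))$ and $b=\dH(f(x'),f(x))$. The point $f(x')$ is within $M$ of $[e,f(x)]$, so $\dH(e,f(x))\geq a+b-2M$. From \eqref{klein} and \eqref{qi} we get
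$$\Vert\kappa(f(x))-\kappa(f(x'))\Vert^2\leq8\exp(2M-2a)\leq8\exp(2M)\,\lambda^{-2(1-\varepsilon)N}.$$
The last expression tends to $0$ as $N\rightarrow\infty$, and the ball of radius $N$ around $o$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(b)]
Let $C$ be the closed convex hull of $f(V)$ in $\Hinf$, and let $K$ be the closed convex hull of $\kappa(f(V))$ in $E$. In a Banach space, the closed convex hull of a totally bounded set is compact. So $K$ is compact by Lemma \ref{totbound}. The chart $\kappa$ maps the closed ball of radius $T$ around $e$ in $C$ homeomorphically onto a closed subset of $K\cap\{u:\Vert u\Vert\leq\tanh T\}$. This ball is therefore compact, and $C$ is proper.

Next, let $p$ be in the convex hull of finitely many points $f(x_1),\ldots,f(x_n)$. Let $u_1,\ldots,u_n$ be their images in a Klein chart centered at $p$. There are $a_i\geq0$ with sum $1$ such that $\sum_ia_iu_i=0$. Since $\sum_{i,j}a_ia_j\langle u_i,u_j\rangle=0$, we have $\langle u_i,u_j\rangle\leq0$ for some $i$ and $j$, possibly equal. The midpoint $(u_i+u_j)/2$ then has norm at most $1/\sqrt2<\tanh1$. Hence $p$ is within $1$ of the segment $[f(x_i),f(x_j)]$, and so within $M+1$ of $f(V)$. Such points $p$ are dense in $C$, so all of $C$ is within $M+1$ of $f(V)$.
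\end{proof}

\begin{cor} \label{lc}
Let $\Gamma$ be a locally compact group acting on $X$ by automorphisms, with compact open vertex stabilizers and finitely many orbits of vertices. Then $\Gamma$ has a continuous convex cocompact action on $\Hinf$.
\end{cor}

\begin{proof}
The homomorphism $\Gamma\rightarrow\mathrm{Aut}(X)$ is continuous, and we compose it with $\pi$. The closed convex hull $C$ of $f(V)$ is $\Gamma$-invariant, and it is proper by Theorem \ref{Main}(b).

By \eqref{qi}, the elements of $\Gamma$ that move $e$ by at most a given amount send $o$ into a finite set. They lie in finitely many cosets of the stabilizer of $o$, so the action on $C$ is proper.

The set $V$ lies in a bounded neighborhood of $\Gamma o$. By \eqref{qi} and Theorem \ref{Main}(b), the set $C$ lies in a bounded neighborhood of the orbit of $e$. As closed balls in $C$ are compact, the action is cocompact.
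\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
Let the hyperbolic group $\Gamma$ act geometrically on a CAT(0) cube complex $X$. Then $X$ has bounded degree. Its $1$-skeleton is quasi-isometric to $\Gamma$, hence Gromov hyperbolic. Corollary \ref{lc} gives a geometric action of $\Gamma$ on a closed convex subset $C\subseteq\Hinf$ that is a proper metric space. Being convex in a CAT($-1$) space, $C$ is itself CAT($-1$).
\end{proof}

\end{document}
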